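\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\kk}{\Bbbk}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\pD}{{}^{\mathrm p}\!D}
\newcommand{\pH}{{}^{\mathrm p}\!H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title{Local statistics of zeta zeroes of Artin--Schreier covers\\ over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

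\begin{document}

\begin{abstract}
We consider the curves $y^p-y=f(z)$ over a fixed field $\F_q$ of characteristic $p\ge13$, as the degree of the polynomial $f$ grows. We prove that, up to complex conjugation, the $L$-functions dividing the zeta function have the joint $n$-level densities of independent random unitary matrices. This holds for any $n$ and any bounded Fourier support, once $q$ is large in terms of these. For large $q$ we also obtain the mixed moments of the central values, with a power saving. Both results follow from a vanishing theorem for the cohomology of sheaves of exponential sums which is uniform in the representation.
\end{abstract}

\maketitle

\section{Introduction}

The zeta zeroes in a family of curves over $\F_q$ are expected to follow random matrix statistics as the genus grows. Katz and Sarnak \cite{KS} proved this for many families when $q$ is first sent to infinity. For fixed $q$, what is known depends on the scale. In intervals containing many zeroes, Gaussian fluctuations were found by Faifman and Rudnick \cite{FR} for hyperelliptic curves, and by Bucur, David, Feigon, Lal\'in and Sinha \cite{BDFLS} for Artin--Schreier covers. The latter authors also showed that at these scales the factors of the zeta function are independent up to conjugation.

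The scale of the mean spacing is harder. For a single Artin--Schreier $L$-function, Entin \cite{En} computed the $1$-level density for Fourier support in $|\tau|<2-2/p$. Entin and Pirani \cite{EP} computed the $2$-level density for $|\tau_1|+|\tau_2|<2-2/p$, and conjectured that no restriction is needed. Florea, Jones and Lal\'in \cite{FJL} obtained the second absolute moment and a range of moments without absolute values.

For quadratic characters and large fixed $q$, all moments are known by the work of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and of Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. Wang \cite{Wa} deduced the $1$-level density for large support. These proofs use braid groups and a comparison with characteristic zero, which is not available for wildly ramified families. For the family of all characters ramified only at infinity, Sawin \cite{Sa} showed that the moment conjecture would follow from a hypothesis on the vanishing of cohomology. Here we prove a vanishing theorem of this kind for Artin--Schreier covers.

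We now set up notation. Let $q$ be a power of a prime $p\ge 13$, and let $\psi$ be a non-trivial additive character of $\F_p$. Let $d$ be prime to $p$, and put $N=d-1$ and $\nu=(p-1)/2$. For $f\in\F_q[z]$ of degree $d$, the numerator of the zeta function of $C_f:y^p-y=f(z)$ is
\[
P_{C_f}(u)=\prod_{h=1}^{\nu}L(u,f,\psi^h)L(u,f,\psi^{-h}),\qquad L(u,f,\psi^h)=\det\big(1-u\sqrt q\,\Theta_h(f)\big).
\]
Here $\Theta_h(f)$ is a conjugacy class in $U(N)$, with eigenvalues $e^{2\pi i\theta_j(f,\psi^h)}$. We write $\langle\cdot\rangle$ for the average over all $f$ of degree $d$, which is also the average over the family $\mathcal F'_d$ of \cite{BDFLS}. The zeroes near an angle $\theta$, rescaled to unit density, form the multiset
\[
\mathcal Z_h=\{N(\theta_j(f,\psi^h)-\theta+l):1\le j\le N,\ l\in\mathbb Z\}.
\]

\begin{thm}\label{main}
There is an absolute constant $\kappa>0$ with the following property. Let $n+\sigma\le\kappa\log q$, and let $\Phi$ be a Schwartz function on $\mathbb R^n$ with $\widehat\Phi$ supported in $|\tau_1|+\dots+|\tau_n|\le\sigma$. Then for all $\theta\in\mathbb R$ and $1\le h_1,\dots,h_n\le\nu$,
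\[
\Big\langle\sideset{}{^*}\sum_{x_i\in\mathcal Z_{h_i}}\Phi(x_1,\dots,x_n)\Big\rangle=\int_{\mathbb R^n}\Phi(x)\det\Big(\delta_{h_i,h_j}\frac{\sin\pi(x_i-x_j)}{\pi(x_i-x_j)}\Big)_{i,j}\,dx+O_\Phi(1/d).
\]
The star means that no member of a multiset is used twice.
\end{thm}

Averaging over $\theta$ gives the correlations of all the zeroes. The error term is uniform in $q$, so the two limits of Katz and Sarnak can be taken in either order, or together.

\begin{cor}\label{sine}
Fix $s$, and let $d,q\to\infty$ in any manner with $p\ge13$. For distinct $h_1,\dots,h_s\le\nu$, the point processes $\mathcal Z_{h_1},\dots,\mathcal Z_{h_s}$ converge in law to independent sine processes.
\end{cor}

The root numbers of the $L$-functions are not independent. Their relations are indexed by the lattice
\[
\Lambda=\Big\{\mu\in\mathbb Z^\nu:\sum_h h\mu_h\equiv0\bmod p\Big\},
\]
and they produce secondary terms in the moments.

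\begin{thm}\label{moments}
Let $k_1,\dots,k_\nu\ge0$ be integers with $k=\sum k_h\le\kappa\log q$. Then
\[
\Big\langle\prod_h|L(q^{-1/2},f,\psi^h)|^{2k_h}\Big\rangle=\sum_{\mu\in\Lambda,\ |\mu_h|\le k_h}\Big\langle\prod_h\det(-\Theta_h)^{\mu_h}\Big\rangle Q_\mu(N)+O_k(q^{-\kappa d}).
\]
The $Q_\mu$ are polynomials independent of $d$, of degree at most $\sum_h(k_h^2-\mu_h^2)$. The coefficient of $N^{\sum k_h^2}$ in $Q_0$ is
\[
\prod_h\prod_{j=0}^{k_h-1}\frac{j!}{(j+k_h)!}\cdot\prod_P\Big(\big(1-|P|^{-1}\big)^{\sum k_h^2}\ \frac1p\sum_{\zeta^p=1}\prod_h\big|1-\zeta^h|P|^{-1/2}\big|^{-2k_h}\Big),
\]
where $P$ runs over the monic irreducible polynomials and $|P|=q^{\deg P}$.
\end{thm}

This contains the Keating--Snaith asymptotic for a single $L$-function. When all $k_h$ are equal, it gives the moments of $P_{C_f}(q^{-1/2})$.

\begin{rem}
For a given $q$ the support in Theorem \ref{main} is still bounded. We do not prove the conjecture of \cite{EP} for all test functions at a single $q$, and we prove nothing for $p\le11$.
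\end{rem}

These results come from one geometric statement. Let $X_d$ be the affine space of monic polynomials of degree $d$ over $\overline\F_p$. It carries lisse sheaves $V_h$ of rank $N$, with stalks $H^1_c(\A^1,\LL_\psi(hf))$. Put $G_n=\GL_n^{\,\nu}$. A representation $W$ of $G_N$ gives a sheaf $W(V)$ built from $V_1,\dots,V_\nu$. Let $R_\lambda$ be the irreducible representation with highest weight $\lambda=(\lambda^h_i)$, and let $|\lambda|=\sum|\lambda^h_i|$. We identify $\mu\in\mathbb Z^\nu$ with the weight of $\det^\mu=\prod_h\det_h^{\mu_h}$, and put $\|\lambda\|=\min_{\mu\in\Lambda}|\lambda-\mu|$.

\begin{thm}\label{vanish}
There is an absolute constant $d_0$ such that, for $p\ge13$, $d\ge d_0$ prime to $p$, and every $\lambda$,
\[
H^i(X_d,R_\lambda(V))=0\qquad\text{for }i<\min(d,\|\lambda\|)/4000 .
\]
\end{thm}

For $d>|\lambda|$ this is a diagonal computation. The main work is to show that the cohomology is independent of $d$ in a range that does not depend on $\lambda$. We replace $f$ by $f/t$ and let $t\to0$. By stationary phase, the resulting perverse sheaf factors over the critical points of $f$. Only simple and double critical points need to be understood, and these are handled by the circle method.

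The plan of proving uniform stability by comparison with degree zero cohomology comes from \cite{MPPRW}. Perversity replaces the connectivity estimates used there, in the spirit of Kapranov and Schechtman \cite{KSch}. Expanding in irreducible characters follows \cite{Sa,BDPW}. We also use Laumon's stationary phase \cite{La}, convolution modulo Kummer sheaves as in Gabber and Loeser \cite{GL}, and Hayes's form of the circle method \cite{Ha}.

\subsection{Outline of the article}
Section \ref{basic} collects facts on monodromy and representations, and Section \ref{diag} treats the diagonal range. Section \ref{phase} describes the degeneration. In Section \ref{model} we build an explicit model for it, and in Section \ref{sums} we bound exponential sums in the model. Theorem \ref{vanish} is proved in Section \ref{stab} and converted into estimates for averages in Section \ref{avg}. Theorem \ref{moments} follows in Section \ref{mom}, and Theorem \ref{main} in Section \ref{pf}.

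\section{Basic Artin--Schreier theory}\label{basic}

Implied constants are absolute unless indicated. Varieties are over $\kk=\overline\F_p$, coefficients are in $\Ql$, and Tate twists are ignored. We write $\LL_\psi$ for the Artin--Schreier sheaf, and $\LL_\chi$ for the quadratic Kummer sheaf extended by zero. The sheaf $V_h$ is pure of weight one, its dual is $V_{-h}$, and Frobenius acts with the eigenvalues of $\sqrt q\,\Theta_h$. Over $\kk$, any fixed leading coefficient can be scaled to $1$.

A complex $K$ on a smooth variety of dimension $n$ is \emph{shifted perverse} if $K[n]$ is perverse. Let $\tp(Z,K)$ be the largest $i$ with $H^i_c(Z,K)\ne0$. It can be bounded stratum by stratum. For a map $Z\to S$ we have $\tp(Z,K)\le2\dim S+\max_s\tp(Z_s,K)$. Also
\begin{equation}\label{perv}
\tp(Z,K)\le a+\dim Z\qquad\text{if }K\in\pD^{\le a},
\end{equation}
and $\pD^{\le a}$ is preserved by quasi-finite pullback \cite[4.2.4]{BBD}.

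\begin{lem}\label{mono}
\emph{(a)} If $\mu\in\Lambda$, then $\det^\mu(V)$ is constant on $X_d$.

\emph{(b)} Let $\rho$ be an irreducible representation of $G_2$. On the family $z^3+c_1z+c_0$, the sheaf $\rho(V)$ has a non-zero section only if $\rho=\det^\mu$ with $\mu\in\Lambda$.
\end{lem}

\begin{proof}
(a) Twist $\det V_1$ by a constant so that it is trivial at $z^d$. It then has finite order \cite[1.3.4]{De}. This order is a power of $p$, since affine space has no cyclic covers of degree prime to $p$. Its Frobenius values lie in $\mathbb Q(\zeta_p)$, so they are $p$th roots of unity. The automorphism $\zeta_p\mapsto\zeta_p^h$ carries them to the corresponding values for $V_h$. By Chebotarev, $\det V_h\simeq(\det V_1)^h$ geometrically.

(b) On the line $c_0=0$, each $V_h$ has monodromy group $\mathrm{SL}_2$, because $p>5$ \cite{Ka1}. It is the Fourier transform of $\LL_\psi(z^3/h^2)$, so $V_1,\dots,V_\nu$ are pairwise non-isomorphic. A rank one twist relating two of them would have order at most $2$, and would therefore be trivial. By the Goursat--Kolchin--Ribet criterion \cite[1.8.2]{Ka2}, the joint monodromy group is $\mathrm{SL}_2^{\,\nu}$. So $\rho=\det^\mu$, and then $\rho(V)=\LL_\psi(2c_0\sum h\mu_h)$.
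\end{proof}

\subsection{Stable pairs}
Let $W$ be a representation of $G_n$, and $\rho$ an irreducible representation of $G_k$ acting on the first $k$ coordinates. We write $W[\rho]=\operatorname{Hom}_{G_k}(\rho,W)$, a representation of $G_{n-k}$.

Let $e\in\{1,2\}$, and let $G_e$ act on the last $e$ coordinates. A \emph{pair} $(W',W)$ consists of $W$ and a $G_{n-e}$-subrepresentation $W'\subset W^{G_e}$. For $r<n-e$, we call it \emph{$r$-stable} if the following hold for $0\le j\le r$, with the subgroups taken to fix the first $j$ coordinates.
\begin{enumerate}
\item[(S1)] The map of coinvariants $W'_{G_{n-e-j}}\to W_{G_{n-j}}$ is bijective.
\item[(S2)] No $\det^\mu$ with $0\ne\mu\in\Lambda$ occurs in $W'|_{G_{n-e-j}}$ or in $W|_{G_{n-j}}$.
\end{enumerate}
In that case $(W'[\rho],W[\rho])$ is $(r-k)$-stable.

A dominant weight of $\GL_n$ is a pair of partitions $(\alpha,\beta)$, its positive and negative parts. The representation is cut out by Young symmetrizers from the traceless tensors of type $(|\alpha|,|\beta|)$, that is, those killed by all contractions \cite{Ko}. Inserting zeroes into $\lambda$ thus gives representations $R_\lambda(n)\subset R_\lambda(n+1)$ for all $n\ge N$.

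\begin{lem}\label{pairs}
Let $N\ge4$ and $\Delta(\lambda,\mu)=\max_h\#\{i:\lambda^h_i\ne\mu_h\}$. Suppose that $\Delta(\lambda,0)\le\Delta(\lambda,\mu)$ for all $\mu\in\Lambda$. Then $(R_\lambda(n),R_\lambda(n+e))$ is $\lfloor(n+1)/8\rfloor$-stable for all $n\ge N$.
\end{lem}

\begin{proof}
For (S1), we show that for $n\ge2j$ the projection to the first $j$ coordinates identifies the $\GL_{n-j}$-coinvariants of the traceless tensors with all tensors of the same type in dimension $j$. Let $\epsilon_i$ be the standard basis. The projection is onto, since all pairings between the vectors $\epsilon_i+\epsilon_{j+i}$ and the covectors $\epsilon_l^*-\epsilon_{j+l}^*$ vanish. By the first fundamental theorem, a $\GL_{n-j}$-invariant functional is built from the first $j$ coordinates and from contractions over the other $n-j$. On traceless tensors, such a contraction is minus the contraction over the first $j$ coordinates. So the functional factors through the projection.

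For (S2), let $\mu\neq0$. At rank $N$ we have $\Delta(\lambda,\mu)+\Delta(\lambda,0)\ge N$, so $\Delta(\lambda,\mu)\ge N/2$. At any rank $n\ge N$ it follows that $\Delta(\lambda,\mu)\ge\max(N/2,n-N)\ge n/3$. But if $\det^\mu$ occurs in the restriction to $G_{n-j}$, then interlacing gives $\Delta(\lambda,\mu)\le2j<n/3$.
\end{proof}

\section{The diagonal range}\label{diag}

The next result is a cohomological form of the moment computation in \cite[Section 9]{BDFLS}.

\begin{prop}\label{diagonal}
If $d>|\lambda|$, then $H^i(X_d,R_\lambda(V))=0$ for $i<|\lambda|/6$.
\end{prop}

\begin{proof}
Let $n<d$ and $T=V_{h_1}\otimes\dots\otimes V_{h_n}$, with $1\le|h_i|\le\nu$. By K\"unneth, $R\Gamma_c(X_d,T)[-n]$ is the cohomology of $\LL_\psi(\sum h_if(z_i))$ on $X_d\times\A^n$. Integrating over $f$ restricts us to
\[
Z=\Big\{z\in\A^n:\sum h_iz_i^j=0\text{ for }0\le j<d\Big\}.
\]
Let $\Pi$ be the poset of partitions of $\{1,\dots,n\}$ such that $\sum_{i\in b}h_i\equiv0\bmod p$ for each block $b$. By Vandermonde, $Z$ is the union of the diagonals $Z_\pi$ for $\pi\in\Pi$. The phase vanishes there, so $H_c^{2d-i}(X_d,T)=H_c^{n-i}(Z)$.

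Resolve the constant sheaf of $Z$ by the constant sheaves of the $Z_{\pi_j}$, summed over chains $\pi_0<\dots<\pi_j$. Diagonals of different dimensions have cohomology of different weights. So the spectral sequence degenerates, and gives the Goresky--MacPherson formula
\[
H^*_c(Z)=\bigoplus_\pi H^*_c(Z_\pi)\otimes H^*(\Pi_{\le\pi},\Pi_{<\pi}).
\]
The poset $\Pi_{\le\pi}$ is a product over the blocks of $\pi$. No block is a singleton, so the factor for $b$ has dimension at most $|b|/2-1$. Hence
\[
\sum_i\dim H_c^{2d-i}(X_d,T)\,t^i=\sum_{\pi\in\Pi}\prod_{b\in\pi}w_b(t),
\]
where $w_b$ vanishes at $0$ to order at least $|b|/2-1$. This is at least $|b|/6$ if $|b|\ge3$. A block of size two pairs some $V_h$ with its dual, and has $w_b=1$.

As $N\ge n$, the sheaf $T$ is the direct sum, over partial matchings of dual factors, of the traceless part of the unmatched factors. By induction on $n$, the generating polynomial for the traceless part of $T$ is the sum over those $\pi$ with no block of size two. It therefore vanishes to order at least $n/6$. Take $n=|\lambda|$ and apply Poincar\'e duality.
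\end{proof}

\section{Stationary phase}\label{phase}

A \emph{coprime factor} of a polynomial $g$ is a monic divisor $D$ such that $g/D$ is invertible modulo $D$. In a family of polynomials, the coprime factors of a given degree form an \'etale scheme over the base. A \emph{marked family} $(Z,f,D)$ is a polynomial $f$ over a smooth variety $Z$, together with a coprime factor $D$ of $f'$. It is \emph{versal} if, at each closed point $b$, the derivative of $f$ along $Z$ gives a surjection $T_bZ\to\kk[z]/D_b$.

\begin{lem}\label{coord}
Let $y$ be a root of $D_b$ of multiplicity $k_y$. The following hold \'etale locally at $(b,y)$, for suitable changes $\phi$ of the coordinate $z$ over $Z$.

\emph{(a)} For any $a$ we have $f+D^3a=f\circ\phi$, with $\phi$ canonical.

\emph{(b)} We have $f=\big(f_b+\sum_{i<k_y}c_{y,i}(z-y)^i\big)\circ\phi$ for some functions $c_{y,i}$ on $Z$. If the family is versal, the map $(c_{y,i})_{y,i}:Z\to\A^{\deg D}$ is smooth at $b$.
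\end{lem}

\begin{proof}
(a) Put $\phi=z+D^2w$. The equation becomes $(f'/D)w+Dw^2(\cdots)=a$, which has a unique solution by Hensel's lemma.

(b) By (a), it suffices to solve the equation modulo the cube of the local factor of $D$. At the closed point its linearization is $(\dot c,\dot\phi)\mapsto\sum\dot c_i(z-y)^i+f_b'\dot\phi$. This is surjective, so Hensel's lemma applies again. The differential of $(c_{y,i})$ is the map in the definition of versality.
\end{proof}

For $k_y=1$ or $2$, we may use the normal forms $z^2+c_0$ and $z^3+c_1z+c_0$ in (b).

For affine $Z$, let $Z^\eta$ be the locus $t\ne0$ in the henselization of $Z\times\A^1_t$ along $t=0$. Let $S$ be the strict localization of $Z\times\A^1_t$ at a geometric point $(b,0)$, and let $\pi_y$ be the map to $S$ from the strict localization of $\mathbb P^1_S$ at $y$.

\begin{lem}\label{local}
There are lisse sheaves $V_{h,D}$ of rank $\deg D$ on $Z^\eta$ whose restriction over each $S$ is $\bigoplus_{D_b(y)=0}R^1\pi_{y*}\LL_\psi(hf/t)$. They commute with base change in $Z$. If $f$ has degree prime to $p$ and invertible leading coefficient, and $\deg D=\deg f'$, then $V_{h,D}=V_h(f/t)$.
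\end{lem}

\begin{proof}
By Lemma \ref{coord}(a) we may add $z^MD^3$ to $f$. So we may assume that $f$ has degree prime to $p$ and invertible leading coefficient. Extend $\LL_\psi(hf/t)$ by zero to $\mathbb P^1_S$. It is locally acyclic over $S$ where $t\neq0$. It is also locally acyclic where $f$ is \'etale, because $\LL_\psi(w/t)$ is universally locally acyclic over the $t$-line \cite[1.3.1.2]{La}. The remaining locus is finite over $S$, so the complexes $R\pi_{y*}$ commute with base change, by Deligne's theorem \cite[Section 6]{Or}.

The sheaf is zero on the closed fibre. Hence proper base change gives
\[
V_h(f/t)[-1]=\bigoplus_yR\pi_{y*}\LL_\psi(hf/t),
\]
summed over $\infty$ and the roots of $f_b'$. For a constant family this is Laumon's stationary phase decomposition \cite[2.3.3, 2.4.3]{La}. There the summand at $y$ has rank $k_y$, and the summand at $\infty$ vanishes because $f$ is tame at $\infty$. By base change the same holds in general. The decomposition is given by restriction maps, so it is refined when $b$ is replaced by a generization. The projectors onto the roots of $D$ therefore glue to a projector on $Z^\eta$.
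\end{proof}

For a representation $W$ of $G_{\deg D}$, let
\[
F_D(W)=R\Psi\big(W(V_{1,D},\dots,V_{\nu,D})\big)
\]
be the complex of nearby cycles on $Z$ at $t=0$. Modulo any power of $\ell$, a lattice in this sheaf descends to an \'etale neighbourhood of $t=0$, so the usual theory applies. Nearby cycles preserve perversity and commute with duality and external products \cite[Section 4]{Il}, and they commute with smooth pullback. Thus $F_D(W)$ is shifted perverse, with dual $F_D(W^*)$.

Suppose that the family is versal. By Lemmas \ref{coord} and \ref{local}, $F_D(W)$ is locally the smooth pullback from $\prod_y\A^{k_y}$ of a sum of external products. This has three consequences.
\begin{enumerate}
\item[(F1)] $F_D(W)$ lies in degrees at most $\deg D$, and commutes with pullback along maps of versal families.
\item[(F2)] If $D=D_1D_2$ with $D_1,D_2$ coprime, then $F_D(W)=\bigoplus_\rho F_{D_1}(\rho)\otimes F_{D_2}(W[\rho])$.
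\item[(F3)] Let $\mathcal J_k$ be the versal family of all $(f_0,D)$ with $\deg f_0<3k$ and $\deg D=k$, which has dimension $3k$. If $\deg D=k$, then $F_D(W)$ is pulled back from $\mathcal J_k$ along $(f,D)\mapsto(f\bmod D^3,D)$.
\end{enumerate}
In (F1) and (F2) the maps are the natural base change and K\"unneth maps, and they are isomorphisms locally. Property (F3) follows from (F1) and Lemma \ref{coord}(a).

Let $F^{\rm t}$ denote the invariants of wild inertia in $F$. This is a direct summand.

\begin{lem}\label{contract}
Let $X\subset X_d$ be defined by the vanishing of some coefficients, and let $D=f'/d$. Then
\[
R\Gamma(X,W(V))\simeq R\Gamma(X,F^{\rm t}_D(W))\simeq F^{\rm t}_D(W)_{z^d}.
\]
\end{lem}

\begin{proof}
We work modulo a power of $\ell$. Let $M$ be a multiple of $d$ prime to $p$, and let $T_M$ be the sheaf $W(V(f/t^M))$ on $X\times\mathbb G_m$. The substitution $z\mapsto t^{M/d}z$ identifies $T_M$ with the pullback of $W(V)$. It also shows that $T_M$ is equivariant for an action of $\mathbb G_m$ which contracts $X\times\A^1$ to $(z^d,0)$.

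The cohomology of an equivariant complex is its stalk at the fixed point \cite[Lemma 6]{Br}. Let $j$ and $i$ be the inclusions of $t\ne0$ and $t=0$. Applying this fact to $Rj_*T_M$ and to $i^*Rj_*T_M$ gives
\[
R\Gamma(X,W(V))\otimes R\Gamma(\mathbb G_m)\simeq R\Gamma(X,i^*Rj_*T_M)\simeq(Rj_*T_M)_{(z^d,0)}.
\]
In the limit over $M$, the group $H^1(\mathbb G_m)$ is killed and $i^*Rj_*T_M$ becomes $F^{\rm t}_D(W)$.
\end{proof}

\subsection{Simple and double roots}
Consider a versal family in which $D$ has no triple root, meaning no root of multiplicity at least three. Let $j$ be the inclusion of the locus where $D$ is squarefree. Let $K_D(W)$ be the perverse image of $F_D(W)\to Rj_*j^*F_D(W)$. Let $\Fil^aF_D(W)$ be the largest perverse subobject supported in codimension at least $a$. These constructions commute with smooth pullback, so they satisfy (F1) and (F3). Moreover $K$ satisfies (F2).

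\begin{lem}\label{double}
\emph{(a)} Let $D=z-y$, and let $\mu$ be a character of $G_1$. Then $F_D(\mu)=\LL_\chi(f''(y))^{\sum\mu_h}$ if $\mu\in\Lambda$, and $F_D(\mu)=0$ otherwise.

\emph{(b)} Let $\deg D=2$ and let $\rho$ be irreducible. If $\rho=\det^\mu$ with $\mu\in\Lambda$, then $K_D(\rho)$ is lisse of rank one. Otherwise $K_D(\rho)=Rj_*j^*F_D(\rho)$.

\emph{(c)} The graded piece $\operatorname{gr}^aF_D(W)$ is the direct image of $\bigoplus_\rho\Fil^aF_{D_1}(\rho)\otimes K_{D_2}(W[\rho])$ from the scheme of factorizations $D=D_1D_2$ in which $D_1$ is a square of degree $2a$.
\end{lem}

\begin{proof}
(a) After adjoining $\sqrt{f''(y)/2}$ there is a canonical coordinate $w$ with $f=f(y)+w^2$. The involution $w\mapsto-w$ acts by $-1$ on the cohomology of the Gauss sum. So $V_{h,D}$ is $\LL_\psi(hf(y)/t)\otimes\LL_\chi(f''(y))$, up to a tame character of $t$. The function $f(y)$ is smooth on $Z$, so $\LL_\psi(cf(y)/t)$ has no nearby cycles when $c\neq0$.

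(b) We may work on the family $z^3+c_1z+c_0$. The first case follows from Lemma \ref{mono}(a). In the second case, the K\"unneth formula shows that $F_D(\rho)$ is either zero or pulled back from the $c_1$-line. The cokernel of $F_D(\rho)\to Rj_*j^*F_D(\rho)$ is then dual to the stalk of $\mathcal H^0F_D(\rho^*)$ at $c_1=0$. By perversity this stalk injects into the generic stalk, on which wild inertia acts trivially by (a). So it is a stalk of $F^{\rm t}$, and it vanishes by Lemmas \ref{contract} and \ref{mono}(b).

(c) Locally $F_D(W)$ is a sum of external products. The factor at a double root is an extension of $K$ by a subobject supported on $c_1=0$. The product of these two-step filtrations has the stated graded pieces. Every non-zero subobject of the $a$th piece has support of codimension exactly $a$, so the product filtration is $\Fil$. The identifications are induced by (F2), and hence are global.
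\end{proof}

\section{A model}\label{model}

Call $\mu\in\Lambda$ \emph{even} or \emph{odd} according to the parity of $\sum\mu_h$. The element $\mu_0=(p,0,\dots,0)$ is odd. Let $\Gamma_n\subset G_n$ be the common kernel of the $\det^\mu$ with $\mu\in\Lambda$ even. It contains the permutation matrices, embedded diagonally.

Let $W$ be a representation of $G_n$. If the equal coordinates of $y\in\A^n$ form blocks of sizes $n_1,\dots,n_c$, we put $\widetilde{\mathcal A}(W)_y=W^{\Gamma_{n_1}\times\dots\times\Gamma_{n_c}}$. This defines an $S_n$-equivariant subsheaf of the constant sheaf $W$. It descends to a sheaf $\mathcal A(W)$ on the monic polynomials of degree $n$. With $\mathbb D$ denoting Verdier duality, put
\[
\KK(W)=\mathbb D\mathcal A(W^*)[-2n],\qquad\widetilde\KK(W)=\mathbb D\widetilde{\mathcal A}(W^*)[-2n].
\]
Then $\KK(W)$ is a direct summand of the direct image of $\widetilde\KK(W)$, and $\KK$ satisfies (F2).

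\begin{lem}\label{koszul}
\emph{(a)} $\widetilde\KK(W)$ is shifted perverse, and its constituents are constant sheaves on diagonals. Hence $\KK(W)$ is shifted perverse, and its stalk at a polynomial with $c$ distinct roots lies in degrees at most $n-c$.

\emph{(b)} $R\Gamma_c(\A^n,\KK(W))=W_{\Gamma_n}[-2n]$.
\end{lem}

\begin{proof}
Part (b) follows by contracting to $z^n$ and dualizing.

For (a), note that $\widetilde{\mathcal A}$ lies in the triangulated category generated by the constant sheaves of the diagonals. So it suffices to show that $\widetilde{\mathcal A}$ is shifted perverse. It is a sheaf, so we need only bound its costalks. By factorization and contraction, the required bound is $H^i_c(\A^n,\widetilde{\mathcal A})=0$ for $i\le n$. These groups are independent of the characteristic, since this is true for each diagonal. We compute them over $\mathbb C$.

We claim that $H^*_c(\mathbb R^n,\widetilde{\mathcal A})$ is concentrated in degree $n$. For $w\in S_n$, let $C_w$ be the set $x_{w(1)}\le\dots\le x_{w(n)}$, with strict inequality at the descents of $w$. These sets partition $\mathbb R^n$, and the length of $w$ gives a filtration by closed subsets. Let $W_i\subset W^{\Gamma_1^n}$ be the invariants of $\Gamma_2$ in the positions $w(i),w(i+1)$. At a point of $C_w$, the stalk is the intersection of the $W_i$ over those $i$ with $x_{w(i)}=x_{w(i+1)}$.

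The dual canonical basis \cite{Lu} is a weight basis of $W$ such that the kernel of each simple raising operator is spanned by a subset of it. Take this basis for the ordering $w$. Then each $W_i$ is spanned by a subset. So on $C_w$ the sheaf is a direct sum of constant sheaves, extended by zero, on products of a line with open or closed half-lines. Such a product has compactly supported cohomology only in degree $n$, if at all. This proves the claim.

Now stratify $\mathbb C^n$ by the order relations among the real parts. A stratum is $\mathbb R^c\times\prod\mathbb R^{n_i}$ with $c\ge1$. By the claim it contributes only in degree $n+c$.
\end{proof}

Return to a versal family with no triple root. Let $\KK_D$ be the pullback of $\KK$ along $D$, and put
\[
K^+_D(W)=\KK_D(W),\qquad K^-_D(W)=\KK_D(W\otimes{\det}^{-\mu_0})\otimes\LL_\chi(\Res(D,f'/D)).
\]

\begin{lem}\label{compare}
$K_D(W)$ is the direct image with compact support of $\bigoplus_\rho K^-_{D^-}(\rho)\otimes K^+_{D^+}(W[\rho])$ from the scheme of all factorizations $D=D^-D^+$ into coprime monic factors.
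\end{lem}

\begin{proof}
On the squarefree locus, Lemma \ref{double}(a) attaches a weight in $\Lambda$ to each root. Let $D^-$ collect the roots of odd weight. If all weights are even, we get the local system $\KK_D(W)$. If all are odd, there is an extra factor $\LL_\chi(\prod f''(y))=\LL_\chi(\disc D\cdot\Res(D,f'/D))$. The discriminant gives the sign character of $S_n$, which is absorbed by the twist by $\det^{-\mu_0}$. This proves the lemma on the squarefree locus.

It remains to compare the extensions across a double root. The sheaf $\mathcal A$ is lisse there for $\rho=\det^\mu$ with $\mu\in\Lambda$ even, and is extended by zero for all other irreducible $\rho$. By duality and Lemma \ref{double}(b), the two sides agree when the two weights have the same parity. If the parities differ, the monodromy on the double cover ordering the two roots is $-1$. So $Rj_*=j_!$ on that summand, as required.
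\end{proof}

\subsection{Roots at infinity}\label{glue}
Let $g$ be a polynomial over a smooth variety $Z$, of degree $n$ off a smooth divisor $\partial$ and of degree $n-e$ on $\partial$. The scheme $Z^\natural$ of coprime factors $g^\natural$ of degree $n-e$ is \'etale over $Z$, and is an isomorphism over $\partial$. Let $(W',W)$ be a pair. By (F2), on $Z^\natural\setminus\partial$ we can write $\KK_g(W)=\KK_{g^\natural}(W')\oplus\KK''$.

Define $\overline\KK_g(W',W)$ by gluing $\KK_g(W)$ on $Z\setminus\partial$ to $\KK_{g^\natural}(W')\oplus j_!\KK''$ on $Z^\natural$, where $j_!$ is extension by zero across $\partial$. The second piece is the pushout of $j_!\KK_g(W)\leftarrow j_!\KK_{g^\natural}(W')\to\KK_{g^\natural}(W')$. So the construction is independent of $\KK''$ and functorial in the pair.

We carry this out on the space of all $g=uz^{n-e+1}\gamma+g_0$, with $\gamma$ monic of degree $e-1$, $\deg g_0\le n-e$ and $\deg g\ge n-e$. There both pieces are shifted perverse, so they glue. We then pull back to other families.

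The same construction applies to $F$, $\Fil^aF$ and $K$ when $g$ is $f'$ divided by a coprime factor. It gives shifted perverse sheaves $\overline F$ and $\overline K$, and a filtration of $\overline F$. Property (F2) and Lemmas \ref{double}(c) and \ref{compare} remain true with a bar on the left side and on the last tensor factor. Indeed, they hold off $\partial$ and for the summand $W'$ on $Z^\natural$, and everything else is extended by zero.

\section{Exponential sums in the model}\label{sums}

By a \emph{line} we mean either $\{v=1\}$ with coordinate $x=u$, or $\{u=1\}$ with coordinate $x=v$, in the $(u,v)$-plane. We consider two types of \emph{data} $(E,\KK)$ of degree $n$.

\emph{Type A.} Fix a line and a monic polynomial $P$ of degree $N+e-n$. Let $E$ be the space of $g$ such that
\[
Pg=uz^{N+e}+vz^N+(\text{terms of degree}<N)
\]
with $(u,v)$ on the line. Its coordinates are $x$ and the coefficients of $g$ in degrees less than $n-e$. We take $\KK=\overline\KK_g(W',W)$. The datum is $r$-stable if the pair is.

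\emph{Type B.} Let $E$ be the space of monic $g$ of degree $n$, let $\KK=\KK(W)$, and put $e=0$ and $x=0$. The datum is $r$-stable if $r<n$ and $W^{\Gamma_{n-j}}=0$ for $0\le j\le r$.

By Lemma \ref{koszul}, for any subvariety $Z\subset E$ and any lisse sheaf $\LL$ on $Z$,
\begin{equation}\label{triv}
\tp(Z,\KK\otimes\LL)\le n+\dim Z+O(1).
\end{equation}
We will often \emph{divide out} a fixed monic $g_1$ of degree $j\ge1$. On the set of $g=g_1g_2$ with $g_2$ prime to $g_1$, the complex $\KK$ is a direct sum of complexes $\KK_2[-i]$ with $i\le j-1$. Each $\KK_2$ is a datum of degree $n-j$ in the variable $g_2$. It is $(r-j)$-stable if $\KK$ is $r$-stable.

\subsection{Residue classes}
On a product $J$ of a torus and a connected unipotent group, a \emph{Kummer sheaf} is a lisse sheaf of rank one and finite order prime to $p$. It is multiplicative, it comes from the torus, and it has no cohomology unless it is constant.

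We will use one observation repeatedly. If all constituents of $\pH^i(M)$ are constant for $i>a$, then
\begin{equation}\label{const}
M\in\pD^{\le a'},\qquad a'=\max\big(a,\ \tp(J,M)-\dim J\big).
\end{equation}
Indeed, suppose the highest non-zero $\pH^i(M)$ has $i>a$. It has a constant quotient, so $H_c^{i+\dim J}(J,M)\neq0$.

\begin{lem}\label{conv}
Let $m$ and $b$ be monic polynomials, let $s\ge0$, and let
\[
J=(\kk[z]/m)^\times\times\big(1+w\kk[w]\bmod w^{s+1}\big).
\]
Let $\pi(g)=(g\bmod m,\ w^ng(1/w))\in J$. Take as domain the monic $g$ of degree $n$ prime to $mb$, or only those with no triple root. Put $M=R\pi_!\big(\KK(W)\otimes\LL_\chi(\Res(b,g))\big)$.

\emph{(a)} For $i>n+n/p$, all constituents of $\pH^i(M)$ are Kummer sheaves.

\emph{(b)} Suppose also that $i>3n/2-\dim J$. If $b$ is a square, these constituents are constant. If $b$ has a simple root which is not a root of $m$, there are none.
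\end{lem}

\begin{proof}
Let $U\subset\A^1$ be the complement of the roots of $mb$. Put $\LL=\LL_\chi(b(y))$ and $\iota(y)=(z-y,1-yw)\in J$. For large $r$, the monic polynomials of degree $r$ prime to $m$ form a bundle of affine spaces over $J$. The cover ordering their roots is totally ramified on the small diagonal. Hence the product map $U^r\to J$ is dominant, and surjective on fundamental groups.

On $J\times U$ put $\tau_j(\xi,y)=\xi\iota(y)^{-j}$, and define $T_jK=R\mathrm{pr}_{J!}(\tau_j^*K\otimes\LL^j)[1]$. The complex $\widetilde\KK$ lies in $\pD^{\le n}$ and in the category generated by the diagonals. So does its extension by zero from the locus with no triple root. Both are therefore built from sheaves $\Ql[\dim Z]$ on diagonals $Z$, placed in perverse degrees at most $n$. So it suffices to prove the lemma, with both thresholds lowered by $n$, for
\[
M_0=T_{j_1}\cdots T_{j_c}\delta_1,\qquad j_1+\dots+j_c=n,
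\]
where $\delta_1$ is the skyscraper sheaf at the identity.

The functor $T_j$ raises perverse degrees by at most one, and takes a Kummer sheaf to a sum of its shifts. We claim that if $p\nmid j$ and $K$ is simple perverse with $\pH^1(T_jK)\ne0$, then $K$ is a shifted Kummer sheaf.

By adjunction, the simple perverse sheaf $(\tau_j^*K\otimes\LL^j)[1]$ has a non-zero map to a pullback from $J$. It is therefore itself such a pullback \cite[4.2.6.2]{BBD}. So all translates of $K$ by the $\iota(y)^j$ are isomorphic. The quotients of these elements generate $J$, so $K$ is lisse. Iterating the isomorphism shows that the pullback of $[-j]^*K$ to $U^r$ is a sum of shifts of $(\LL^j)^{\boxtimes r}$. Hence $[-j]^*K$ has monodromy in $\{\pm1\}$, and $K$ is trivialized by the isogeny $[2j]$. This proves the claim. At most $n/p$ of the $j_i$ are divisible by $p$, which gives (a).

For (b), the truncation of $M_0$ above degree $n/p$ splits according to the Kummer sheaf $L$ that occurs, since distinct Kummer sheaves have no extensions in any degree. We have
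\[
R\Gamma_c(J,M_0\otimes L^{-1})=\bigotimes_iR\Gamma_c\big(U,(\iota^*L^{-1}\otimes\LL)^{j_i}\big)[1].
\]
The sheaf $\iota^*L^{-1}\otimes\LL$ is non-constant if $b$ is a square and $L$ is non-constant. It is non-constant for every $L$ if $b$ has a simple root outside $m$. In these cases the factors with $j_i=1$ lie in degrees at most $0$, so the product lies in degrees at most $n/2$. The argument for \eqref{const} now shows that $L$ does not occur above degree $\max(n/p,\,n/2-\dim J)$.
\end{proof}

\subsection{A sieve}
For a finite set $\Sigma\subset\kk$, let $E^\Sigma$ be the set of $g\in E$ with no triple root and no root in $\Sigma$. Write $E^\circ=E^\varnothing$.

\begin{lem}\label{sieve}
There is an absolute constant $C_0$ such that, for every $r$-stable datum, every $\Sigma$ and every $c\ne0$,
\[
\tp(E^\Sigma,\KK\otimes\LL_\psi(cx))\le2n-r/3+C_0.
\]
\end{lem}

\begin{proof}
We use induction on $r$. For $r<0$ the bound follows from \eqref{triv}, so let $r\ge0$.

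We first show that $\tp(E,\KK\otimes\LL_\psi(cx))\le3n/2+O(1)$. In type B the cohomology vanishes by Lemma \ref{koszul}(b). In type A, passing to coinvariants maps $\KK$ to the constant sheaf $W_{G_n}$, whose twist by $\LL_\psi(cx)$ has no cohomology. By (S1) and (S2), on each fibre of $x$ the cone of this map is $\KK(W_0)[1]$, where $W_0$ has no $\Gamma$-coinvariants. After making $g$ monic, the fibre of $x$ is a fibre of the map $\pi$ of Lemma \ref{conv}, with $m=b=1$ and $s\le e$. By Lemma \ref{conv}(b), Lemma \ref{koszul}(b) and \eqref{const}, we have $R\pi_!\KK(W_0)\in\pD^{\le3n/2}$. This gives the bound.

For $g\notin E^\Sigma$, let $g_1$ be the part of $g$ formed by the roots in $\Sigma$ and the triple roots. Stratify by the shape of $g_1$, and put $j=\deg g_1\ge1$. Then $g_1$ depends on at most $j/3$ parameters. If $j>r$, then \eqref{triv} bounds the stratum by $2n-2r/3+O(1)$.

Suppose $j\le r$. At most two roots of $g$ can tend to infinity, so $(g_1,g_2)\mapsto g_1g_2$ is finite and bijective onto the stratum. We fibre over $g_1$ and divide it out. By induction, the top degree on the stratum is at most
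\[
2j/3+(j-1)+2(n-j)-(r-j)/3+C_0=2n-r/3+C_0-1.
\]
The excision sequence for $E^\Sigma\subset E$ completes the proof, provided $C_0$ is large.
\end{proof}

\subsection{Linear phases}
Fix $Q$ with $0\le2Q\le n-e$, and let $\eta$ be an affine function on $E$. A monic $m$ with $\deg m\le Q$ is a \emph{denominator} of $\eta$ if
\[
\eta(g)=\eta_m(g\bmod m)+\eta_\infty(g)+cx+\text{constant}.
\]
Here $\eta_m$ is linear, and $\eta_\infty$ is a linear form in the $s=n-e-Q-\deg m$ coefficients of $g$ just below degree $n-e$.

Every $\eta$ has a denominator. By counting dimensions, there is an $m$ of degree at most $Q$ such that the linear part of $\eta$ kills $m,zm,\dots,z^{Q-1}m$. In degrees below $\deg m+Q$, the linear part then depends only on $g\bmod m$.

We call $\eta$ \emph{major} if it is a function of $x$ and $g\bmod m$, for some $m$ with $\deg m\le Q$ and $m\mid(\rad m)^3$.

\begin{prop}\label{arcs}
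Let $b$ be monic, and put $T(\eta)=\tp\big(E^\circ,\KK\otimes\LL_\chi(\Res(b,g))\otimes\LL_\psi(\eta)\big)$.

\emph{(a)} If $\eta$ is not major, then $T(\eta)\le2n-Q+n/p+O(1)$.

\emph{(b)} The same bound holds if some simple root of $b$ is not a root of some denominator of $\eta$.

\emph{(c)} Let the datum be $r$-stable and let $b$ be a square. Suppose that $\eta$ has a denominator divisible by $b$, with $\eta_\infty=0$ and, in type A, $c\neq0$. Then $T(\eta)\le\max(2n-Q+n/p,\ 2n-r/3)+O(1)$.
\end{prop}

\begin{proof}
Let $m$ be the denominator, and let $\Sigma$ be its set of roots. Stratify $E^\circ$ by the part $g_1$ of $g$ with roots in $\Sigma$. It divides $(\rad m)^2$. If $j=\deg g_1>Q$, use \eqref{triv}. Otherwise divide out $g_1$, which raises degrees by at most $j$. In the variable $g_2$ the phase has the same form, with $\eta_m$ replaced by $\eta_m(g_1\,\cdot)$. The new $\eta_\infty$ vanishes if and only if the old one does, and in that case $c$ is unchanged.

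Let $H=(\kk[z]/m)^\times\times\A^s$, which has dimension $n-e-Q$. Map $g_2$ to $H$ by its residue and its $s$ highest free coefficients. Let $M$ be the direct image with compact support of $\KK_2\otimes\LL_\chi(\Res(b,g_2))\otimes\LL_\psi(cx)$. The rest of the phase is a function $\eta'$ on $H$, and we must bound $\tp(H,M\otimes\LL_\psi(\eta'))$.

The conclusions of Lemma \ref{conv}, with $n-j$ in place of $n$, hold for $M$ once the thresholds are raised by $O(1)$. In type B this is the lemma itself. In type A, the locus $u=0$ is covered by the lemma in degree $n-j-e$. On $u\neq0$, apply the lemma to $g_2/u$, with $s+e$ in place of $s$. Pull the result back along $\{x:u\ne0\}\times H\to J$, twist by $\LL_\psi(cx)\otimes\LL_\chi(u)^{\deg b}$, and integrate over $x$. Both maps have fibres of dimension at most one. Kummer sheaves go to sums of shifted Kummer sheaves, and constant sheaves go to constant complexes.

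In case (a), either $\eta_\infty\ne0$, or $\eta_m$ is non-zero on the multiples of $(\rad m)^3$, and hence on those of $g_1\rad m$. So $\eta'$ is a non-constant affine function on every fibre of the map from $H$ to its torus. The Kummer constituents of $M$ then contribute nothing. In case (b) there are no constituents above the thresholds. In both cases \eqref{perv} bounds the stratum by
\[
j+\max\big((n-j)(1+1/p)+n-Q,\ 3(n-j)/2\big)+O(1)\le2n-Q+n/p+O(1).
\]

In case (c), the constituents above the thresholds are constant. Lemma \ref{sieve} gives $\tp(H,M)\le2(n-j)-(r-j)/3+C_0$. Now apply \eqref{const} to $M$, and then \eqref{perv} to $M\otimes\LL_\psi(\eta')$.
\end{proof}

\section{Stability}\label{stab}

Let $d$ be large, and let $d'=d+e$ be the next integer prime to $p$. Let $B$ be the space of polynomials
\[
f=uz^{d'}/d'+vz^d/d+(\text{terms of degree}<d),\qquad(u,v)\neq(0,0).
\]
It has dimension $d+2$. Its tangent space contains all polynomials of degree at most $d$, so every coprime factor of $f'$ gives a versal family. The same is true of the subfamilies $u=1$ and $(u,v)=(0,1)$. For a pair $(W',W)$ with $n=N+e$, Section \ref{glue} gives a shifted perverse sheaf $\overline F$ on $B$. Let $B'\subset B$ be the preimage of either line.

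\begin{thm}\label{key}
If $(W',W)$ is $\lfloor d/8\rfloor$-stable and $c\neq0$, then
\[
\tp(B',\overline F\otimes\LL_\psi(cx))\le2d-d/3000+O(1).
\]
\end{thm}

\begin{proof}
Put $\delta=1/1000$.

\emph{Step 1: many multiple roots.} Let $Z\subset B'$ be the locus where $f'$ has a squarefull divisor of degree at least $\delta d$. We may choose such a divisor $\prod(z-y)^{k_y}$ of degree $\delta d+O(1)$. Divisibility by it imposes $\sum(k_y-\lfloor k_y/p\rfloor)$ independent conditions on $f$, and its roots give at most $\frac12\sum k_y$ parameters. Since $1/2-1/p>1/3$, we get $\dim Z\le d-\delta d/3+O(1)$. By \eqref{perv}, any complex in $\pD^{\le d+2}$ on a scheme quasi-finite over $Z$ satisfies the bound of the theorem. We discard such pieces whenever they appear.

\emph{Step 2: reduction to the model.} Stratify $B'$ by the degree of the part $D_1$ of $f'$ formed by its triple roots. As in Lemma \ref{sieve}, the space of pairs $(f,D_1)$ is finite and bijective over each stratum. By (F2), $\overline F$ is there a sum of terms $F_{D_1}(\rho)\otimes\overline F_{f'/D_1}$. Filter the second factor by Lemma \ref{double}(c).

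We are left with complexes $S\otimes\overline K_{f'/D}$ in $\pD^{\le d+2}$, on spaces of pairs $(f,D)$. Here $D$ is a squarefull coprime factor of some degree $k$, and $f'/D$ has no triple root. By Step 1 we may assume $k<\delta d$. By (F1) and (F3), $S$ is pulled back from $\mathcal J_k$ and lies in degrees at most $k$.

Next use Lemma \ref{compare} to split $f'/D$ into an odd and an even part. If the odd part has degree at most $(N+e-k)/2$, call it $b$ and call the even part $g$. Otherwise fix $x$ as well, call the odd part $g$, and call the monic even part $b$. In both cases $b$ is prime to $D$ and has no triple root. By Step 1 we may assume that the double roots of $b$ account for degree less than $\delta d$.

Now fix $b$ and a point of $\mathcal J_k$. Then $f$ ranges over an affine space $Y$, with the condition that $g$ has no triple root. The map $f\mapsto g$ is an affine map from $Y$ to a space $E$, of type A in the first case and of type B in the second. The degree $n$ of this datum satisfies
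\[
n=d-k-\deg b+O(1),\qquad n\ge(d-k)/2.
\]
The resultants of $D$ with $b$ and with $g$ are constant on $Y$. So our complex is a sum of shifts of pullbacks of complexes
\[
\mathcal M=\KK\otimes\LL_\chi(\Res(b,g))\otimes\LL_\psi(cx),
\]
extended by zero from $E^\circ$. Each datum is $r$-stable with $r=\lfloor d/8\rfloor-k-\deg b$. In type B this follows from (S2), because odd elements of $\Lambda$ are non-zero.

We will show that
\begin{equation}\label{goal}
\tp(Y,\mathcal M)\le2n-d/60+O(1).
\end{equation}
Restoring $b$ and its stalk adds at most $2\deg b$, by Lemma \ref{koszul}(a). Restoring $\mathcal J_k$ and $S$ adds at most $7k$. The total is at most $2d+5k-d/60+O(1)$, which suffices.

\emph{Step 3: the major arcs.} Let $Y'$ be the image of $Y$ in $E$, and let $\Xi$ be the space of affine functions vanishing on $Y'$. Let $\Xi_0\subset\Xi$ consist of those depending only on $g\bmod D^3$. Then $\dim\Xi_0\le3k$. Take $Q=\lfloor d/4-2\delta d\rfloor$, so that $2Q\le n-e$.

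Suppose that $b$ has at most $Q$ simple roots. We claim that every major $\xi\in\Xi$ lies in $\Xi_0$. Write its modulus as $m_0m_1$, with $m_0\mid D^3$ and $m_1$ prime to $D$. The roots of $bm_1$ have multiplicity at most $5<p$, so every class modulo $bm_1$ is the class of a derivative. Also
\[
\deg\big(D^5(bm_1)^2\big)\le5\delta d+2(Q+\delta d)+2Q\le d.
\]
By the Chinese remainder theorem, we can therefore move within $Y$ by multiples of $D^5$ so as to change $g\bmod m_1$ arbitrarily, and in type A also $x$. This leaves $g\bmod D^3$ unchanged. Since $\xi$ vanishes on $Y'$, it depends only on $g\bmod m_0$. This proves the claim.

Put $T_1=2n-Q+n/p+O(1)$, and apply Proposition \ref{arcs} to $\eta=cx+\xi$.
\begin{itemize}
\item If $b$ has more than $Q$ simple roots, part (b) gives $T(\eta)\le T_1$ for all $\xi$.
\item Otherwise, part (a) gives $T(\eta)\le T_1$ for $\xi\notin\Xi_0$.
\item If $\xi\in\Xi_0$ and $b$ is not a square, part (b) with $m=D^3$ gives $T(\eta)\le T_1$.
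\item If $\xi\in\Xi_0$ and $b$ is a square, then $\deg b<\delta d$. Part (c) with $m=D^3b$ gives $T(\eta)\le\max(T_1,T_0)$, where $T_0=2n-r/3+O(1)$.
\end{itemize}

\emph{Step 4: summing the arcs.} Orthogonality gives
\[
R\Gamma_c(E\times\Xi,\mathcal M\otimes\LL_\psi(\xi))=R\Gamma_c(Y',\mathcal M)[-2\dim\Xi].
\]
Hence $\tp(Y',\mathcal M)\le\max(T_1,\ T_0+6k-2\dim\Xi)$, where the second term is present only if $b$ is a square. The fibres of $Y\to Y'$ are affine spaces of dimension $\dim Y-\dim E+\dim\Xi$. This dimension is at most $d/p+1$, since two points of a fibre have the same derivative.

So the first term contributes at most
\[
T_1+2d/p+O(1)\le2n-\Big(\frac14-2\delta-\frac3p\Big)d+O(1)\le2n-\frac d{60}+O(1).
\]
This is where we use $p\ge13$. If $b$ is a square, then $\dim Y-\dim E\le\deg b-2k+O(1)$. So the second term contributes at most
\[
T_0+2k+2\deg b+O(1)\le2n-d/24+5\delta d+O(1).
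\]
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
By Lemma \ref{mono}(a) we may translate $\lambda$ by $\Lambda$, so we may assume that Lemma \ref{pairs} applies. Take $(W',W)=(R_\lambda(N),R_\lambda(N+e))$. Theorem \ref{key} holds for the direct summand $\overline F{}^{\rm t}$ of $\overline F$. Call its bound $a$.

On either line, the Fourier transform of $Rx_!\overline F{}^{\rm t}$, taken without shift, lies in degrees at most $a$ away from the origin. By Fourier inversion, $Rx_!\overline F{}^{\rm t}$ is an extension of a constant complex by a complex in degrees at most $a$. Let $B_{u,v}$ be the fibre of $B$ over $(u,v)$. Using first the line $v=1$ and then the line $u=1$, we get for $i>a$
\[
H^i_c(B_{0,1},\overline F{}^{\rm t})\simeq H^i_c(B_{1,1},\overline F{}^{\rm t})\simeq H^{i+2}_c(\{u=1\},\overline F{}^{\rm t}).
\]
After rescaling $z$, the fibre $B_{0,1}$ is $X_d$, and $\{u=1\}$ is $X_{d'}$ if $e=1$. If $e=2$, the monomial $z^{d+1}$ is missing. This does not change the cohomology of $W^*(V)$, because $p\mid d+1$ and $\LL_\psi(w^pz^{d+1})\simeq\LL_\psi(wz^{(d+1)/p})$.

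By (F1), duality and Lemma \ref{contract}, we conclude that for $d\ge d_0$ and $i<d/4000$,
\[
H^i(X_d,R_\lambda(N)^*(V))\simeq H^i(X_{d'},R_\lambda(N+e)^*(V)).
\]
Repeat this until the degree exceeds $|\lambda|$, and apply Proposition \ref{diagonal}. Since $|\lambda|\ge\|\lambda\|$, this proves the theorem for the dual of $R_\lambda$. Duality preserves $\|\lambda\|$, so the theorem holds for every $\lambda$.
\end{proof}

\section{Averages of characters}\label{avg}

Let $\chi_\lambda$ be the character of $R_\lambda$, evaluated at $(\Theta_1,\dots,\Theta_\nu)$. Let $\varrho(\lambda)$ be the number of $(h,i)$ with $\lambda_i^h+N-i\notin[0,N-1]$. Equivalently, it is the sum of the sides of the Durfee squares of all the partitions $\alpha^h,\beta^h$.

The following bound uses equations of low degree for the squarefree polynomials. Such equations were used for the same purpose by Gou, Wang and Xu \cite{GWX}, following Sawin and Shusterman.

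\begin{lem}\label{betti}
For $\lambda\ne0$ we have $\sum_i\dim H^i_c(X_d,R_\lambda(V))\le C^{|\lambda|+d\varrho(\lambda)}$, with $C$ absolute.
\end{lem}

\begin{proof}
By Pieri's rule, $R_\lambda(V)$ is a summand of a tensor product of at most $2\varrho(\lambda)$ sheaves $\bigwedge^aV_{\pm h}$ or $\operatorname{Sym}^aV_{\pm h}$, of total degree $|\lambda|$. By K\"unneth, $\bigwedge^aV_h$ is the cohomology of $\LL_\psi(h\sum_{g(y)=0}f(y))$ on the monic $g$ of degree $a$. For $\operatorname{Sym}^aV_h$ one tensors with $\LL_\chi(\disc g)$.

Adjoin as variables the power sums $s_1,\dots,s_{d+2a}$ of the roots of $g$, subject to Newton's identities. These equations and the phase are quadratic. For a symmetric power, impose $\disc g\ne0$ by adjoining the unique $g_1,g_2$ of degree less than $a$ with $g_1g+g_2g'=1$. Then replace $\LL_\chi(\disc g)$ by the Gauss sum of the form $\sum_{0\le i,j<a}s_{i+j}w_iw_j$, whose determinant is $\disc g$.

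We obtain an Artin--Schreier sheaf on an affine variety with $O(|\lambda|+d\varrho(\lambda))$ variables and equations. The phase and the equations have degree at most three. For bounded degrees, Katz \cite[Theorem 12]{Ka3} bounds the sum of the Betti numbers exponentially in the number of variables and equations.
\end{proof}

For $d>|\lambda|$, the character $\chi_\lambda$ is a universal polynomial in the $\tr\Theta_h^{\pm j}$, of weighted degree at most $|\lambda|$ \cite{Ko}. With the leading coefficient fixed, $f$ is equidistributed modulo any polynomial of degree at most $d$. So the average of $\chi_\lambda$ is a number $M_\lambda$ independent of $d$ and of the leading coefficient, as in \cite[Section 9]{BDFLS}.

\begin{prop}\label{char}
There is an absolute $\kappa_1>0$ such that the following hold for $1\le A\le\kappa_1\log q$ and $d\ge d_0$.

\emph{(a)} If $\varrho(\lambda)\le3A$, then $|M_\lambda|\le q^{-|\lambda|/24}$.

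\emph{(b)} Let $|\lambda|\le AN$ and $\varrho(\lambda)\le A$. If $\|\lambda\|\ge N/2$, then $|\langle\chi_\lambda\rangle|\le q^{-d/32000}$. Otherwise $\lambda=\mu+\lambda'$ for a unique $\mu\in\Lambda$ with $|\lambda'|<N/2$, and
\[
\langle\chi_\lambda\rangle=\langle{\det}^\mu\rangle M_{\lambda'},\qquad\sum|\mu_h|\le2A,\qquad\varrho(\lambda')\le3A.
\]

\emph{(c)} Sum $|\langle\chi_\lambda\rangle|$ over the $\lambda$ in (b) supported on a given set of at most $A$ indices $h$. The sum is $O_A(1)$, and the terms with $\|\lambda\|\ge N/2$ contribute $O_A(q^{-d/64000})$.
\end{prop}

\begin{proof}
Suppose that $H^i(X_d,R_\lambda^*(V))=0$ for $i<i_0$. The trace formula, Deligne's bounds \cite{De} and Lemma \ref{betti} give $|\langle\chi_\lambda\rangle|\le C^{|\lambda|+d\varrho(\lambda)}q^{-i_0/2}$.

For (a), take $d=|\lambda|+1$ or $|\lambda|+2$, and use Proposition \ref{diagonal}. The first part of (b) follows from Theorem \ref{vanish}. The formula in the second part follows from Lemma \ref{mono}(a), applied to each leading coefficient. For the inequalities, note that $N\sum|\mu_h|\le|\lambda|+|\lambda'|$, and that translation by $\mu$ changes $\varrho$ by at most $\sum|\mu_h|$.

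For (c), a weight with $|\lambda|=j$ is a tuple of at most $2A$ partitions of total size $j$. There are at most $\min((4A)^j,4^{j+A})$ of these. Use the first bound to sum over $\lambda'$, and the second to sum over the $\lambda$ with $\|\lambda\|\ge N/2$.
\end{proof}

\section{General moments}\label{mom}

\begin{proof}[Proof of Theorem \ref{moments}]
We may assume $d\ge d_0$. For $U\in U(N)$ and an integer $l\ge0$, the dual Cauchy identity gives
\[
|\det(1-U)|^{2l}=\sum_\lambda(-1)^{|\lambda|}d_\lambda\chi_\lambda(U),
\]
summed over the weights with entries in $[-l,l]$. If $\lambda=\mu+(\alpha,\beta)$ with $|\mu|\le l$, then $d_\lambda$ is the dimension of the representation of $\GL_{2l}$ with highest weight
\[
(N-\beta^t_{l+\mu},\dots,N-\beta^t_1,\ \alpha^t_1,\dots,\alpha^t_{l-\mu}).
\]
Here $t$ denotes the transposed partition. By Weyl's dimension formula, $d_\lambda$ is a polynomial in $N$ of degree $l^2-\mu^2$, whose coefficients grow polynomially in $|\alpha|+|\beta|$.

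Take the product over $h$, with $l=k_h$, and apply Proposition \ref{char} with $A=2k$. The terms with $\|\lambda\|\ge N/2$ go into the error. For the others put
\[
Q_\mu(N)=\sum_{\lambda'}(-1)^{|\lambda'|}M_{\lambda'}\prod_hd_{\mu_h+\lambda'^h},
\]
summed over all $\lambda'$, of any size, whose $h$th component has entries in $[-k_h-\mu_h,k_h-\mu_h]$. By Proposition \ref{char}(a) the series converges, and its terms with $|\lambda'|\ge N/2$ also go into the error. This proves the asymptotic formula.

For $\mu=0$, the leading coefficient of $d_\lambda$ is $s_{\alpha^t}(1^l)s_{\beta^t}(1^l)\prod_{j<l}j!/(j+l)!$, where $s$ denotes a Schur function. The stable decomposition of mixed tensors \cite{Ko} gives, modulo $x^{N+1}$,
\[
\sum_{\alpha,\beta}(-x)^{|\alpha|+|\beta|}s_{\alpha^t}(1^l)s_{\beta^t}(1^l)\chi_{(\alpha,\beta)}(U)\equiv(1-x^2)^{l^2}\det(1-xU)^l\det(1-xU^{-1})^l.
\]
Take the product over $h$, average, and let $d\to\infty$ in each coefficient. In the Euler product of $L(u,f,\psi)$, the values at the primes become independent uniform $p$th roots of unity. Since $1-x^2=\prod_P(1-x_P^2)$ with $x_P=(x/\sqrt q)^{\deg P}$, the right side becomes
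\[
\prod_P\Big((1-x_P^2)^{\sum k_h^2}\,\frac1p\sum_{\zeta^p=1}\prod_h(1-\zeta^hx_P)^{-k_h}(1-\zeta^{-h}x_P)^{-k_h}\Big).
\]
Each factor is $1+O_k(x_P^3)$, so the product is holomorphic for $|x|<q^{1/6}$. Setting $x=1$ gives the leading coefficient of $Q_0$.
\end{proof}

\section{Proof of main theorem}\label{pf}

Let $U_1,\dots,U_\nu$ be independent Haar-distributed matrices in $U(N)$.

\begin{lem}\label{traces}
If $n+\sigma\le\kappa_1\log q$ and $d\ge d_0$, then
\[
\sum_{|k_1|+\dots+|k_n|\le\sigma N}\Big|\Big\langle\prod_i\tr\Theta_{h_i}^{k_i}\Big\rangle-\mathbb E\prod_i\tr U_{h_i}^{k_i}\Big|\ll_{n,\sigma}N^{n-1}.
\]
\end{lem}

\begin{proof}
Write $\prod_i\tr U_{h_i}^{k_i}=\sum_\lambda c_\lambda(\mathbf k)\chi_\lambda$. The difference in question is $\sum_{\lambda\ne0}c_\lambda(\mathbf k)\langle\chi_\lambda\rangle$.

Weyl's character formula describes $c_\lambda(\mathbf k)$ as follows. For each $h$, place particles of type $h$ at $0,\dots,N-1$. For each $i$, choose a particle of type $h_i$ and move it by $k_i$. Then $c_\lambda(\mathbf k)$ is a signed count of the choices for which the particles of each type $h$ end at the positions $\lambda^h_j+N-j$. In particular, only weights with $|\lambda|\le\sigma N$ and $\varrho(\lambda)\le n$, supported on $\{h_1,\dots,h_n\}$, can occur.

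Fix $\lambda\ne0$, and count the choices together with $\mathbf k$. Suppose that $s$ distinct particles are chosen. Some starting position, determined by $\lambda$, ends up empty, so its particle must be chosen. This leaves $O_n(N^{s-1})$ choices of particles. Their final positions are determined up to order. This fixes the sum of the $k_i$ for each chosen particle, and leaves $O_{n,\sigma}(N^{n-s})$ choices of $\mathbf k$. Hence $\sum_{\mathbf k}|c_\lambda(\mathbf k)|\ll_{n,\sigma}N^{n-1}$, uniformly in $\lambda\neq0$. Now apply Proposition \ref{char}(c) with $A=n+\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $d\ge d_0$. By Poisson summation, the sum without the star equals
\[
N^{-n}\sum_{\mathbf k\in\mathbb Z^n}\widehat\Phi(\mathbf k/N)\,e^{-2\pi i\theta\sum k_i}\prod_i\tr\Theta_{h_i}^{k_i}.
\]
By Lemma \ref{traces}, its average differs from the same average for the $U_h$ by $O_{n,\sigma}(\|\widehat\Phi\|_\infty/N)$.

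By inclusion and exclusion, the starred sum is a combination of unstarred sums for restrictions of $\Phi$ to diagonals. These restrictions satisfy the same support condition. So the starred averages also agree up to $O_\Phi(1/N)$. Finally, the rescaled eigenangles of $U_h$ form a determinantal process with kernel $\sin\pi x/(N\sin(\pi x/N))$. This gives the stated integral, up to $O_\Phi(1/N)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sine}]
Since $q\to\infty$, Theorem \ref{main} eventually applies to every $\Phi$ with $\widehat\Phi$ of compact support. Take such a $\Phi\ge0$ which is at least $1$ on the unit cube. Translating $\Phi$ changes only the phase of $\widehat\Phi$. So the proof above bounds the mass that the correlation measures give to any unit cube, uniformly.

By density, the correlation measures therefore converge against all Schwartz functions. Their limits are the correlation measures of independent sine processes. These have densities bounded by $1$, so they determine the law, and the method of moments gives convergence in law.
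\end{proof}

\end{document}
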